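# Shadows of every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every compact set $A\subset\mathbb R^n$ of positive volume is shown to have a linear image $\widetilde A$, of the same volume, such that
$$|P\widetilde A|\ge |A|^{k/n}$$
for every $k$ and every orthogonal projection $P$ of rank $k$. Ball proved this for convex bodies and $k=n-1$. The estimate is optimal for each $k$, and the extremal convex bodies are determined. The method also gives a sharp upper bound for central sections of all dimensions.

A.M.S. Subject Classification: 52A20, 52A40, 94A17

## §0. Introduction.

This paper asks how large the smallest shadows of a set can be made by a volume-preserving linear map. The orthogonal projection onto a subspace $E$ of $\mathbb R^n$ is written $P_E$, and $|\cdot|$ denotes volume in the appropriate dimension.

In [B₂], Ball showed that a convex body has an affine image of volume 1 whose shadows on all hyperplanes have volume at least 1. He also raised the corresponding question for shadows of other dimensions. Section 1 answers it: the same bound holds in every dimension, one position serves all dimensions at once, and convexity is unnecessary. The positions can even be chosen so that the property passes to Cartesian products. Section 2 identifies the convex bodies for which nothing better is possible. Section 3 bounds sections from above. The matching lower bound for sections is a conjecture of Vaaler, which is **not** settled here; what the present results say about it is explained at the end.

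The proofs use the entropy $h(X)=-\int f\log f$ of a random vector $X$ with density $f$. Call $X$ *admissible* if it has a density, a finite second moment and finite entropy. A finite second moment bounds entropy from above, and $h(X)\le h(P_EX)+h(P_{E^\perp}X)$. Hence every projection of an admissible vector is admissible in its own subspace. If $X$ takes its values in a compact set $A$, Jensen's inequality gives
$$h(X)\le\log|A|,\tag{1}$$
with equality only when $X$ is uniform on $A$.

The effect of a change of position on shadows is easy to describe. Let $T$ be invertible and put $\Sigma=(T^*T)^{-1}$. Let $B$ be a $k\times n$ matrix of rank $k$, and let $E$ be the row space of $BT^{-1}$. Write $BT^{-1}=MU$, where the rows of $U$ form an orthonormal basis of $E$. Then $B\Sigma B^*=MM^*$, and so
$$|P_ETA|=\frac{|BA|}{\det(B\Sigma B^*)^{1/2}},\qquad h(P_ETX)=h(BX)-\tfrac12\log\det(B\Sigma B^*).\tag{2}$$
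For fixed $T$, every $k$-dimensional subspace $E$ arises in this way, even if $B$ is required to have orthonormal rows.

## §1. The local isoperimetric inequality in all dimensions.

Vaaler's conjecture [V], in the form given in [B₂], asserts that a symmetric convex body has a linear image of volume 1 whose $k$-dimensional central sections all have volume at least 1. A shadow contains the corresponding section, so the statement for shadows is a natural consequence to aim for. Ball obtained it for $k=1$ in [B₁] and for $k=n-1$ in [B₂].

For the remaining $k$, the estimates known to the author lose an exponential factor. Klartag [K] found a position giving the lower bound $c^k$, with $c>0$ an absolute constant. The slicing theorem of Klartag and Lehec [K-L] gives $c^{n-k}$ in the isotropic position. If only *coordinate* subspaces are considered, the bound 1 follows from the box theorem of Bollobás and Thomason [Bo-T]. The main result removes both the loss and the restriction.

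**Theorem 1.** *Let $A$ be a compact subset of $\mathbb R^n$ of positive volume. There is a linear map $T$ of determinant 1 such that, for every $1\le k\le n$ and every $k$-dimensional subspace $E$,*
$$|P_ETA|\ge|A|^{k/n}.$$

For no $k$ can the right side be multiplied by a constant greater than 1: the cube is extremal for every $k$, by Theorem 5 below.

Ball's proof applies John's theorem [J] to the polar projection body and then uses an inequality of Loomis–Whitney type. That inequality is known to extend to subspaces of any dimension (see [G-K-Z, §3]). The projection body, however, only describes shadows on hyperplanes. Here it is dispensed with, and John's variational argument is applied directly to a family of determinant constraints. The inequality that is needed is quoted as a lemma.

**Lemma 2.** *Let $X=(X_1,\dots,X_r)$ be a random vector in $\mathbb R^n=\mathbb R^{n_1}\oplus\dots\oplus\mathbb R^{n_r}$ whose blocks are independent and admissible. Let $(E_i)_1^m$ be subspaces and $(c_i)_1^m$ non-negative numbers such that each of the $r$ diagonal blocks of $\sum c_iP_{E_i}$ is an identity matrix. Then*
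$$h(X)\le\sum_1^m c_i\,h(P_{E_i}X).$$

For $r=1$ the hypothesis reads $\sum c_iP_{E_i}=I_n$. The lemma is then the entropy form [C-CE] of the geometric Brascamp–Lieb inequality ([Br-L], [B₁], [L], [Ba]). The case $r>1$ is used only in Theorem 4. It is the geometric case of the inequality of Anantharam, Jog and Nair [A-J-N], and is proved in this form in [A-C-Z, §3].

Applied to a Gaussian vector, the lemma shows that if the matrices $B_i$ have orthonormal rows and $\sum c_iB_i^*B_i=I_n$, then
$$\det\Sigma\le\prod_1^m\det(B_i\Sigma B_i^*)^{c_i}\tag{3}$$
for every positive definite $\Sigma$.

Theorem 1 is a consequence of the following statement about random vectors.

**Theorem 3.** *Let $X$ be an admissible random vector in $\mathbb R^n$. There is a linear map $T$ of determinant 1 such that, for every non-zero subspace $E$,*
$$h(P_ETX)\ge\frac{\dim E}{n}\,h(X).$$

In other words, there is a Gaussian vector $G$ with $h(G)=h(X)$ and $h(BG)\le h(BX)$ for *every* surjective linear map $B$. Aras and Courtade [A-C] compare with Gaussians of the same entropy for a prescribed weighted sum of such entropies. In Theorem 3 one Gaussian does for each $B$ separately.

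**Proof of Theorem 1.** Let $X$ be uniform on $A$, so that $h(X)=\log|A|$, and take $T$ from Theorem 3. The vector $P_ETX$ lies in the compact set $P_ETA$. By (1),
$$\log|P_ETA|\ge h(P_ETX)\ge\frac kn\log|A|.\qquad\square$$

**Proof of Theorem 3.** The assertion is unchanged when $X$ is multiplied by a positive scalar, so assume that $h(X)=0$. By (2), it is enough to find a positive definite $\Sigma$ of determinant 1 such that
$$\det(B\Sigma B^*)\le e^{2h(BX)}\tag{4}$$
for every matrix $B$ with $n$ columns and independent rows. One then takes $T=\Sigma^{-1/2}$.

First let $\mathcal B$ be a *finite* family of such matrices which includes the $n$ coordinate functionals. Consider the positive semidefinite $\Sigma$ satisfying (4) for all $B\in\mathcal B$. They form a closed set, which is bounded because the diagonal entries are bounded, and which contains small positive multiples of $I_n$. So this set has an element $\Sigma$ of largest determinant, and $\Sigma$ is positive definite. It will be shown that
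$$\det\Sigma\ge1.\tag{5}$$

Put $Y=\Sigma^{-1/2}X$, and let $E_B$ be the row space of $B\Sigma^{1/2}$. Let $E_1,\dots,E_m$ be the subspaces $E_B$ for those $B\in\mathcal B$ which give equality in (4). By (2),
$$h(P_{E_i}Y)=0,\qquad 1\le i\le m.\tag{6}$$

Suppose that $I_n$ is not a non-negative combination of the $P_{E_i}$. A finitely generated cone is closed, so there is a symmetric $S$ with $\operatorname{tr}S>0$ and $\operatorname{tr}(SP_{E_i})\le0$ for each $i$. After subtracting a small multiple of $I_n$ from $S$, all these inequalities are strict. Set
$$\Sigma_t=\Sigma^{1/2}(I_n+tS)\Sigma^{1/2}.$$
If the rows of $U$ form an orthonormal basis of $E_B$, then
$$\frac{\det(B\Sigma_tB^*)}{\det(B\Sigma B^*)}=\det(I+tUSU^*)=1+t\operatorname{tr}(SP_{E_B})+O(t^2).$$
For small $t>0$, therefore, the conditions (4) which were equalities become strict, and the finitely many others remain true. But $\det\Sigma_t=(1+t\operatorname{tr}S+O(t^2))\det\Sigma$ exceeds $\det\Sigma$, which is a contradiction.

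Thus $\sum c_iP_{E_i}=I_n$ for some $c_i\ge0$. Lemma 2 and (6) give
$$-\tfrac12\log\det\Sigma=h(Y)\le\sum_1^m c_i\,h(P_{E_i}Y)=0,$$
which is (5).

The conditions (4) survive if $\Sigma$ is scaled down. So, for each finite $\mathcal B$ as above, the positive semidefinite matrices of determinant 1 satisfying (4) on $\mathcal B$ form a non-empty compact set. These sets have the finite intersection property, and any point common to all of them is the required $\Sigma$. $\square$

The cube is a product of intervals. The next theorem shows that, once put in a suitable position, arbitrary sets can take the place of the intervals.

**Theorem 4.** *To each compact set $A$ of volume 1, in any dimension, one can assign an image $\widetilde A$ under a linear map of determinant 1, in such a way that every shadow of every finite product $\widetilde A_1\times\dots\times\widetilde A_r$ has volume at least 1. Equivalently,*
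$$|B_1\widetilde A_1+\dots+B_r\widetilde A_r|\ge\det\Big(\sum_1^rB_jB_j^*\Big)^{1/2}$$
*for all linear maps $B_j$ into a common space $\mathbb R^k$.*

For sets on the line this is contained in the work of Zamir and Feder [Z-F].

**Proof.** The two formulations are equivalent by (2). Let $X_A$ be uniform on $A$. It suffices to find positive definite matrices $\Sigma_A$ of determinant 1 with the following property. For any $A_1,\dots,A_r$, repetitions being allowed, (4) holds for every $B$ when $X=(X_{A_1},\dots,X_{A_r})$ has independent blocks and $\Sigma=\Sigma_{A_1}\oplus\dots\oplus\Sigma_{A_r}$. Indeed, (1) and (2) then show that $\widetilde A=\Sigma_A^{-1/2}A$ will do.

The conditions in which $r=1$ and $B$ is a coordinate functional confine each $\Sigma_A$ to a compact set, which is non-empty by the preceding proof. By Tychonoff's theorem it is enough to satisfy finitely many further conditions. These involve finitely many distinct sets $A_1,\dots,A_s$, each repeated at most $N$ times. By reordering blocks and inserting zero columns, they may be regarded as conditions (4), for $B$ in a finite family $\mathcal B$, on a single vector $X$ made up of $N$ independent copies of each $X_{A_j}$.

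Let $\Gamma$ be the group of matrices which permute copies of the same $X_{A_j}$. Enlarge $\mathcal B$ so that it contains the coordinate functionals and the coordinate projections onto the blocks, and is invariant under right multiplication by $\Gamma$. Let $\mathcal S$ be the space of symmetric block-diagonal matrices commuting with $\Gamma$; it contains the identity.

Maximise $\det\Sigma$ over the positive semidefinite members of $\mathcal S$ satisfying (4) on $\mathcal B$, and define $Y$ and $E_1,\dots,E_m$ as before. If $S\in\mathcal S$ then $\Sigma_t\in\mathcal S$. So the separation argument, carried out inside $\mathcal S$, produces $M=\sum c_iP_{E_i}$, with $c_i\ge0$, such that
$$\operatorname{tr}(SM)=\operatorname{tr}S\qquad\text{for all }S\in\mathcal S.$$

The group $\Gamma$ preserves $\mathcal B$, $\Sigma$ and the law of $X$, so it permutes the $E_i$. After averaging over $\Gamma$, it may be assumed that $M$ commutes with $\Gamma$. The block-diagonal part of $M$ then belongs to $\mathcal S$, and the last display forces it to be the identity. Lemma 2 and (6) now give $\det\Sigma\ge1$.

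On the other hand, (4) for the projection onto a block says that this block of $\Sigma$ has determinant at most 1. So every block has determinant exactly 1. $\square$

## §2. The extremal bodies.

Fix $1\le k\le n-1$. Call a convex body $C\subset\mathbb R^n$ *$k$-extremal* if every affine image of $C$ of volume 1 has a $k$-dimensional shadow of volume at most 1. These are the bodies for which Theorem 1 cannot be improved in dimension $k$.

**Theorem 5.** *A convex body is $k$-extremal if and only if it is affinely equivalent to a product $C_1\times\dots\times C_r$ of convex bodies whose dimensions $d_1,\dots,d_r$ have the following property. There are sets $J_1,\dots,J_m\subset\{1,\dots,r\}$ and positive numbers $c_1,\dots,c_m$ with*
$$\sum_{j\in J_i}d_j=k\quad\text{for each }i,\qquad\sum_{i:\,j\in J_i}c_i=1\quad\text{for each }j.\tag{7}$$

The cube satisfies (7) for every $k$: take all $k$-element subsets, with equal weights. If $k$ divides $n$, so does any product of $k$-dimensional bodies.

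In general (7) implies $\sum c_i=n/k>1$, so each $j$ lies in some $J_i$ and outside some other. Hence $d_j\le\min(k,n-k)$. In particular, parallelotopes are the only extremal bodies in Ball's theorem.

The cases of equality in the Brascamp–Lieb inequality were found by Valdimarsson [Va]. For convex bodies the following elementary lemma is enough. Let $N(C)$ be the set of outer unit normals of $C$ at those boundary points where the supporting hyperplane is unique. The body is the intersection of its supporting half-spaces with normals in $N(C)$ ([R, Theorem 18.8]). In particular, $N(C)$ spans $\mathbb R^n$.

**Lemma 6.** *Let $X$ be uniform on a convex body $C$, and let $E$ be a proper non-zero subspace such that $P_EX$ is uniform on $P_EC$. Then $E$ has a linear complement $E'$ with $N(C)\subset E\cup E'$.*

**Proof.** Put $F=E^\perp$ and $D=P_EC$, and let $C_x=\{y\in F:x+y\in C\}$. By hypothesis $|C_x|$ is almost everywhere constant on $D$. The function $|C_x|^{1/\dim F}$ is concave, hence continuous on the interior of $D$, and so it is constant there.

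For interior points $x,x'$ and $0<\lambda<1$,
$$C_{\lambda x+(1-\lambda)x'}\supset\lambda C_x+(1-\lambda)C_{x'}.$$
There is therefore equality in the Brunn–Minkowski inequality, and $C_x$ and $C_{x'}$ are translates. Write $C_x=a(x)+K$ for a fixed convex body $K\subset F$. The same inclusion shows that $a$ is affine. Taking closures,
$$C=\{x+a(x):x\in D\}+K.$$

The first summand is parallel to a complement $G$ of $F$. So the normal cone of $C$ at any point is the direct sum of a cone in $F^\perp=E$ and a cone in $G^\perp$. If it is a single ray, it lies in one of these two subspaces. Take $E'=G^\perp$. $\square$

**Proof of Theorem 5.** Suppose first that $C=C_1\times\dots\times C_r$ and that (7) holds. Rescale the factors to have volume 1. Let $B_i$ be the coordinate projection onto the factors indexed by $J_i$. Then $B_i$ has rank $k$, $|B_iC|=1$ and $\sum c_iB_i^*B_i=I_n$. Given $T$ with $|\det T|=1$, put $\Sigma=(T^*T)^{-1}$. By (3), $\det(B_i\Sigma B_i^*)\ge1$ for some $i$. By (2), the corresponding shadow of $TC$ has volume at most 1.

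Conversely, let $C$ be $k$-extremal, and let $X$ be uniform on $C$. By Theorem 3 it may be assumed that $|C|=1$ and
$$\log|P_EC|\ge h(P_EX)\ge0\qquad\text{for every }E.\tag{8}$$
Let $\mathcal E$ be the set of $k$-dimensional $E$ with $|P_EC|=1$. It is non-empty by extremality, and compact because $|P_EC|$ depends continuously on $E$.

The matrix $\frac knI_n$ lies in the convex hull of $\{P_E:E\in\mathcal E\}$. Otherwise, since all these matrices have trace $k$, there would be a symmetric $S$ with $\operatorname{tr}S=0$ and $\operatorname{tr}(SP_E)>0$ on $\mathcal E$. By (2), the logarithms of the volumes of the $k$-dimensional shadows of $e^{tS}C$ are the numbers
$$\log|P_EC|+t\operatorname{tr}(SP_E)+O(t^2),$$
with an error uniform in $E$. On some neighbourhood of $\mathcal E$ the first term is non-negative and $\operatorname{tr}(SP_E)$ is bounded below by a positive constant. Outside that neighbourhood the first term is bounded below by a positive constant. So all these numbers are positive for small $t>0$, contrary to extremality.

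Consequently there are $E_1,\dots,E_m\in\mathcal E$ and $c_i>0$ with
$$\sum_1^m c_iP_{E_i}=I_n,\qquad\sum_1^m c_i=\frac nk.\tag{9}$$
For $E=E_i$ there is equality throughout (8), so $P_{E_i}X$ is uniform on $P_{E_i}C$. Let $E_i'$ be the complement supplied by Lemma 6.

Let $W_1,\dots,W_r$ be the non-zero subspaces of the form $V_1\cap\dots\cap V_m$, where each $V_i$ is $E_i$ or $E_i'$. Their union contains $N(C)$, so they span $\mathbb R^n$. They are distinct joint eigenspaces of the projections onto $E_i$ along $E_i'$, so their sum is direct. It follows that $E_i=\bigoplus_{j\in J_i}W_j$ for some set $J_i$. With $d_j=\dim W_j$, this is the first half of (7).

Each of the inequalities $\langle x,u\rangle\le\max_{z\in C}\langle z,u\rangle$, $u\in N(C)$, which define $C$ involves only one of the vectors $P_{W_j}x$. So the isomorphism $x\mapsto(P_{W_1}x,\dots,P_{W_r}x)$ carries $C$ onto a product of convex bodies of dimensions $d_j$.

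Finally, let $L_j=\bigcap_{l\ne j}W_l^\perp$. This subspace has dimension $d_j$ and is orthogonal to $E_i$ whenever $j\notin J_i$. By (9),
$$d_j=\sum_i c_i\operatorname{tr}(P_{E_i}P_{L_j})\le d_j\sum_{i:\,j\in J_i}c_i .$$
When summed over $j$, the left side gives $n$ and the right side gives $k\sum c_i=n$. So there is equality for each $j$, which is the second half of (7). $\square$

**Remark.** Suppose that $C$ is not affinely a product of bodies of lower dimension. Then, in the position (8), Lemma 6 shows that $|P_EC|>1$ for all proper non-zero subspaces simultaneously.

## §3. Sections, and a remark on Vaaler's conjecture.

Theorem 3 can be applied to measures other than the uniform one. A second choice gives a counterpart of Theorem 1 in which sections replace shadows and the cross-polytope $B_1^n$ replaces the cube.

**Theorem 7.** *Let $C$ be a convex body in $\mathbb R^n$ with $0$ in its interior. There is a linear map $T$ of determinant 1 such that, for every $1\le k\le n$ and every $k$-dimensional subspace $F$,*
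$$k!\,|TC\cap F|\le\big(n!\,|C|\big)^{k/n}.$$

This too is optimal for each $k$. If $\det T=1$, then (3) shows that $T$ does not decrease $k$-dimensional volume on some coordinate subspace. The image of that subspace meets $TB_1^n$ in a set of volume at least $2^k/k!$, whereas $n!\,|B_1^n|=2^n$.

For $k=1$ and symmetric $C$, Theorem 7 is Barthe's estimate for the outer volume ratio [Ba]. The bound $2^k/k!$ for sections of $B_1^n$ itself is due to Meyer and Pajor [M-P]. Bounds for geometric means of finitely many sections, with the same constants, were proved by Meyer [M] and Liakopoulos [Li].

Let $\|\cdot\|$ be the gauge of $C$. As in [M-P], volumes will be expressed through the identity
$$\int_Fe^{-\|x\|}\,dx=k!\,|C\cap F|.$$

**Lemma 8.** *Let $F$ be a $k$-dimensional subspace and let $y\in\mathbb R^n$. The probability density on $F$ proportional to $x\mapsto e^{-\|y+x\|}$ has entropy at least $k+\log(k!\,|C\cap F|)$.*

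**Proof.** Put
$$\phi(s)=\log\int_Fe^{-s\|y+x\|}\,dx\quad(s>0),\qquad\psi(s)=\log\int_Fe^{-\|sy+x\|}\,dx\quad(s\in\mathbb R).$$
The function $\phi$ is differentiable, and the entropy in question is $\phi(1)-\phi'(1)$. A change of variable gives $\phi(s)=\psi(s)-k\log s$. Marginals of log-concave functions are log-concave [P], so $\psi$ is concave. Hence
$$\phi(1)-\phi'(1)=k+\psi(1)-\psi'(1)\ge k+\psi(0).\qquad\square$$

**Proof of Theorem 7.** Let $X$ have density $e^{-\|x\|}/(n!\,|C|)$. The mean of $\|X\|$ is $n$, so
$$h(X)=n+\log(n!\,|C|).$$
Take $T$ from Theorem 3. The vector $TX$ is related to $TC$ as $X$ is to $C$, so it may be assumed that $T$ is the identity. The case $k=n$ is trivial. For $k<n$,
$$h(X)-h(P_{F^\perp}X)\le\frac kn\,h(X)=k+\frac kn\log(n!\,|C|).$$
By the chain rule, the left side is an average over $y\in F^\perp$ of the entropies considered in Lemma 8. It is therefore at least $k+\log(k!\,|C\cap F|)$. $\square$

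For lower bounds on sections, Theorem 1 gives the following.

**Corollary 9.** *Let $C$ be the unit ball of a norm on $\mathbb R^n$, in the position given by Theorem 1. If a $k$-dimensional subspace $F$ is the range of a projection of norm $\lambda$, then*
$$|C\cap F|\ge\lambda^{-k}|C|^{k/n}.$$

**Proof.** Let $Q$ be the projection and put $E=(\ker Q)^\perp$, so that $Q=QP_E$. The map $Q:E\to F$ is the inverse of the Euclidean contraction $P_E:F\to E$, so it does not decrease volume. Since $QC\subset\lambda(C\cap F)$,
$$\lambda^k|C\cap F|\ge|QC|\ge|P_EC|\ge|C|^{k/n}.\qquad\square$$

**Remark.** Vaaler's inequality therefore holds, in a single position, for all 1-complemented subspaces of all dimensions. By the Hahn–Banach theorem these include every line, which recovers the case proved in [B₁].

For general subspaces the conjecture is left open. The proof of Theorem 3 does not adapt, because the Loomis–Whitney inequality fails for sections: a thin diagonal rectangle of area 1 meets both axes in short segments. For hyperplanes, Hensley's estimate [H] shows that the conjecture would follow if the cube had the largest isotropic constant among symmetric bodies. That question is recorded as open in [K-M].
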